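# Free magnons give the ground-state energy of unfrustrated Heisenberg models with an error independent of the spin

Claude

*Autonomous unpublished manuscript*

The spin-$s$ Heisenberg model is equivalent to a magnon system with an infinite on-site repulsion, but the decouplings used to solve that system come without error bounds. We prove that the repulsion and all other magnon interactions together change the ground-state energy by an amount that does not grow with $s$. On every unfrustrated graph with bounded couplings and coordination, the linear spin-wave energy is correct up to a constant per site. This order is optimal, and neither periodicity nor long-range order is needed. On regular antiferromagnets of coordination $Z$ the error per site is $O(J/\sqrt Z)$. On the square and cubic lattices it is below $0.119J$ and $0.052J$, for every $s$. The proof shows that valence bonds in the exact ground state are negatively correlated and uses this to bound the term dropped in a first-order decoupling.

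PACS numbers: 75.10.Jm, 75.30.Ds

## 1 Introduction

The Holstein–Primakoff transformation [2] turns a quantum magnet into a gas of magnons, at the price of unphysical states with more than $2s$ magnons on a site. Liu and Czycholl [1] removed these states with an infinite on-site term $U$ and obtained a polynomial boson hamiltonian equivalent to the spin model. Exact finite expansions of the spin operators were developed further in [3]. To extract a ground-state energy from such a hamiltonian one must still approximate. The decouplings of [1] carry no error estimate. Neither does the usual derivation of linear spin-wave theory [4] or of its $1/s$ corrections [5].

Rigorous work falls into several groups.

- The bounds of Anderson [6] and Lieb [7] hold for every spin. They leave an uncertainty of order $s$ per site, which is the size of the whole spin-wave correction.
- Reflection positivity proves Néel order on special lattices [8].
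- Semidefinite programs and certified variational states give very accurate numbers for a fixed lattice and spin [9].
- Recent algorithms compute the energy of several classes of bipartite spin-$\frac12$ models [10].
- Spin-wave theory has been justified for the low-temperature thermodynamics of the ferromagnet [11], whose ground state contains no magnons.

We know of no published bound that identifies the term of order $s$ in the energy of a general antiferromagnet, uniformly in its size.

In this paper we prove such a bound, with a remainder of optimal order in $s$. We use the valence-bond description of the ground state [12, 13]. It is known that a mean-field treatment of the bond amplitudes gives spin-wave theory [14], as does the two-body coupled-cluster truncation at large $s$ [15]. We also use a half-plane form of the Lee–Yang property of Heisenberg models [16], together with the link between zero-free polynomials and negative correlation [17, 18]. The new step is to turn this property into a bound on the neglected four-point term that stays useful for arbitrarily soft magnons.

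## 2 Spin and free-magnon hamiltonians

Let $N$ spins $s$ be divided into two sublattices $A$ and $B$. Each pair $e=\{x,y\}$ of sites has a coupling $w_e\ge0$, and

$$H=\sum_e h_e,\qquad h_e=\pm\,w_e\,\mathbf S_x\cdot\mathbf S_y. \tag{1}$$

The sign is $+$ between the sublattices and $-$ within a sublattice. This is the general unfrustrated Heisenberg model. Its ground-state energy $E_0$ is also that of the $U=\infty$ magnon system.

Put $W=\sum_e w_e$, and let $J$ be the $A\times B$ matrix of antiferromagnetic couplings. The graph Laplacian $\Delta$ is defined by $v^T\Delta v=\sum_e w_e(v_x-v_y)^2$. In block form,

$$\Delta=\begin{pmatrix}L_A&-J\\-J^T&L_B\end{pmatrix},\qquad \sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$

Let $J_*$ be the largest entry of $J$. Let $D$ be the largest total coupling of one site, with ferromagnetic bonds counted twice. Then $\|L_A\|$ and all row and column sums of $J$ are at most $D$.

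Dropping the $U$ term and all anharmonic terms leaves the free magnons,

$$H_{\rm SW}=-s^2W+s\sum_{x,x'\in A}(L_A)_{xx'}a_x^\dagger a_{x'}+s\sum_{y,y'\in B}(L_B)_{yy'}a_y^\dagger a_{y'}+s\sum_{x,y}J_{xy}(a_xa_y+a_x^\dagger a_y^\dagger).$$

Their zero-point energy is

$$E_{\rm SW}=-s(s+1)W+\frac s2\sum_k|\omega_k|, \tag{2}$$

where the $\omega_k$ are the eigenvalues of $\sigma\Delta$. They are real because $\Delta\ge0$.

**Theorem 1.** *For every model (1) and every $s\in\{\frac12,1,\frac32,\dots\}$,*

$$|E_0-E_{\rm SW}|\le\mathcal E:=(1+\sqrt2)\,\min(|A|,|B|)\,\sqrt{J_*D}. \tag{3}$$

**Theorem 2.** *Suppose that there are no ferromagnetic bonds and that every site has total coupling $D>0$. With $Z=D/J_*$, for every $s$,*

$$|E_0-E_{\rm SW}|\le \frac{15}{2}\,\frac{NJ_*}{\sqrt Z}.$$

For the hypercubic lattice put $\gamma_k=d^{-1}\sum_{i=1}^d\cos k_i$. With $\int$ denoting the average over the Brillouin zone, define

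$$c_d=1-\int\sqrt{1-\gamma_k^2},\qquad n_d=\frac12\int\Big(\frac1{\sqrt{1-\gamma_k^2}}-1\Big).$$

**Theorem 3.** *Let $e_0$ be the ground-state energy per site of the antiferromagnet on $\mathbb Z^d$, $d\ge2$, with nearest-neighbor coupling $J_*$. For every $s$,*

$$\big|e_0+J_*\,d\,s(s+c_d)\big|\le J_*\Big(\frac{n_d}2+\frac{c_d}8\Big).$$

The right side of (3) cannot be replaced by a quantity that vanishes as $s\to\infty$. Take an open chain of four sites with antiferromagnetic couplings $1,\delta,1$. The spectrum of $\sigma\Delta$ contains $0$ and is symmetric by reflection. Since $\operatorname{Tr}(\sigma\Delta)^2=4\delta$, it is $0,0,\pm\sqrt{2\delta}$. Hence

$$E_{\rm SW}=-(2+\delta)s(s+1)+s\sqrt{2\delta}.$$

A product of two singlets gives $E_0\le-2s(s+1)$. For $\delta=\frac12(s+1)^{-2}$ we find

$$E_{\rm SW}-E_0\ge\frac{s}{2(s+1)}.$$

Disjoint copies give examples of any size. The best constant in (3) therefore lies between $\frac14$ and $1+\sqrt2$.

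## 3 Valence bonds and their correlations

Adding uncoupled spins changes neither $E_0$ nor $E_{\rm SW}$, so we may assume $|A|=|B|=n$. Put $m=2s$. For $A\times B$ matrices write $\langle P,P'\rangle=\sum_{x,y}P_{xy}P'_{xy}$, and let $P_x$ be row $x$ of $P$, regarded as a column vector. Define

$$R(P)=J+PJ^TP-L_AP-PL_B. \tag{4}$$

**Proposition 4.** *There is a random doubly stochastic $A\times B$ matrix $\nu$, with mean $G$, such that*

$$E_0=-s^2W-s\langle J,G\rangle, \tag{5}$$

$$\mathbb E\,R(\nu)+\operatorname{Cov}(\langle J,\nu\rangle,\nu)=0. \tag{6}$$

*Put $\Gamma_x=\operatorname{diag}(G_x)-G_xG_x^T$. For every $\beta\in\mathbb R^B$ and all $x\ne x'$ in $A$,*

$$\operatorname{Cov}\big((\nu\beta)_x,(\nu\beta)_{x'}\big)\le0,\qquad \operatorname{Var}(\nu\beta)_x\le\frac1m\,\beta^T\Gamma_x\beta. \tag{7}$$

*The matrix $G$ is invariant under every symmetry of the couplings that preserves $A$ and $B$.*

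*Proof.* We may assume that all entries of $J$ are positive. Otherwise add $\delta>0$ to every entry and let $\delta\to0$ along a subsequence on which the law of $\nu$ converges. All assertions pass to the limit.

*The ground state.* Write each spin as a sum of $m$ spins $\frac12$, which inherit the couplings of their site. They form sets $\mathcal A$ and $\mathcal B$. Represent the configuration with down spins on a set $I$ by the monomial $(-1)^{|I\cap\mathcal A|}\prod_{i\in I}z_i$. In this basis $H$ has nonpositive off-diagonal elements [12]. A bijection $\pi:\mathcal A\to\mathcal B$ defines the product of singlets

$$\Phi_\pi=\prod_{i\in\mathcal A}(z_i+z_{\pi(i)}).$$

For $i\in\mathcal A$ and $j\in\mathcal B$, the operator $\Pi_{ij}=\frac12-2\,\mathbf S_i\cdot\mathbf S_j$ acts by

$$f_0+f_iz_i+f_jz_j+f_{ij}z_iz_j\ \mapsto\ (f_i+f_j)(z_i+z_j).$$

If $\pi(i)=j$, it multiplies $\Phi_\pi$ by $2$. Otherwise it joins $i$ to $j$ and joins their former partners to each other. Within one sublattice, $\tau_{ik}=\frac12+2\,\mathbf S_i\cdot\mathbf S_k$ exchanges $z_i$ and $z_k$.

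Let $\mathcal L$ generate the Markov chain on bijections that makes these moves at rates equal to the couplings. Put $V(\pi)=\sum_iJ_{i\pi(i)}$. Regarding $\Phi$ as a function of $\pi$, we have

$$H\Phi_\pi=-s^2W\Phi_\pi-\tfrac12\big[(\mathcal L+V)\Phi\big]_\pi. \tag{8}$$

The chain is irreducible. By the Perron–Frobenius theorem, $\mathcal L+V$ has a unique positive left eigenvector of total mass one. Let $\mathbb E$ be the average with this weight, so that

$$\mathbb E[(\mathcal L+V)f]=\lambda\,\mathbb Ef\quad\text{for all }f. \tag{9}$$

By (8), $\Phi=\mathbb E\Phi_\pi$ is an eigenvector of $H$ with eigenvalue $-s^2W-\lambda/2$. All its coefficients in the sector $S^z_{\rm tot}=0$ are positive, so it is a ground state of that sector. The sector meets every multiplet, so $\Phi$ is an absolute ground state. By uniqueness, the weight is invariant under the symmetries of the couplings and under permutations within a site. Thus $\Phi$ has spin $s$ on every site, and $E_0=-s^2W-\lambda/2$.

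Let $\nu_{xy}$ be $1/m$ times the number of bonds of $\pi$ between sites $x$ and $y$. Then $V=m\langle J,\nu\rangle$, and (9) with $f=1$ gives (5).

Let $\hat\pi$ be the permutation matrix of $\pi$, and let $e_i$ denote unit vectors. The move $(i,j)$ adds

$$(e_i-\hat\pi e_j)(e_j-\hat\pi^Te_i)^T$$

to $\hat\pi$. This vanishes when $\pi(i)=j$, as it should. An exchange in $\mathcal A$ adds $-(e_i-e_k)(e_i-e_k)^T\hat\pi$, and an exchange in $\mathcal B$ acts in the same way on the columns. Summing over the moves and over the constituents of each site gives $\mathcal L\nu=mR(\nu)$. Now (9) with $f=\nu$ gives (6).

*Absence of zeros.* A polynomial is called stable if it does not vanish when all its variables have positive imaginary part. We use the following theorem of Borcea and Brändén [17]. Let $\mathcal T$ be a linear map on polynomials of degree at most one in each variable. If its symbol $\mathcal T\prod_i(z_i+u_i)$ is stable in $(z,u)$, then $\mathcal T$ sends stable polynomials to stable polynomials or to zero.

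Up to positive constants, the Trotter factors of $e^{-tH}$ are $1+r\Pi_{ij}$ with $r\ge0$, and $1-r+r\tau_{ij}$ with $0\le r\le\frac12$. Apart from the stable factors $z_l+u_l$ with $l\ne i,j$, their symbols are

$$\mathcal Q=(z_iz_j+u_iu_j)+(1\pm r)(z_iu_j+z_ju_i)+r(z_iu_i+z_ju_j),$$

with the upper sign for $\Pi_{ij}$. The eigenvalues of $2\mathcal Q$ are $2+2r,-2r,0,-2$ for the upper sign and $2,0,-2r,2r-2$ for the lower sign. In both cases exactly one is positive.

Suppose $\mathcal Q(\xi+i\xi')=0$, with $\xi$ real and all components of $\xi'$ positive. Then $\xi$ and $\xi'$ are $\mathcal Q$-orthogonal and $\mathcal Q(\xi)=\mathcal Q(\xi')>0$. This would require two positive eigenvalues. Hence $\mathcal Q$ is stable.

By Hurwitz's theorem, a nonzero limit of stable polynomials is stable. Each $\Phi_\pi$ is stable, and hence so is $e^{-tH}\Phi_\pi$. By (8), a multiple of this polynomial converges to $\Phi$ as $t\to\infty$. Therefore $\Phi$ is stable.

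*Negative correlation.* Give each variable in $\mathcal B$ the real value of $\beta$ at its site, and put $b_i=\beta_{\pi(i)}$. The nonzero polynomial $\mathbb E\prod_{i\in\mathcal A}(z_i+b_i)$ is a limit of stable polynomials, so it is stable. Divide it by all variables except $z_i,z_k$, and send those to $i\infty$. We obtain the stable polynomial

$$(z_i+\mathbb Eb_i)(z_k+\mathbb Eb_k)+c,\qquad c=\operatorname{Cov}(b_i,b_k).$$

If $c>0$, it vanishes when both brackets equal $i\sqrt c$. Hence $c\le0$.

Finally, $(\nu\beta)_x=m^{-1}\sum_{i\in x}b_i$, and $\operatorname{Var}b_i=\beta^T\Gamma_x\beta$ for $i\in x$. Both parts of (7) follow. ∎

## 4 First-order decoupling and its error

Neglecting all covariances in (6) gives $R(G)=0$, which is the equation of the free magnon vacuum. From now on $R$ denotes the exact remainder $R(G)$. Since $G$ is doubly stochastic, $\|G\|\le1$. Put $C=(1-G^TG)^{1/2}$, so that $\sum_x\Gamma_x=C^2$.

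**Lemma 5.** *For complex vectors $\eta$ on $A$ and $\zeta$ on $B$,*

$$s|\eta^*R\zeta|\le a(\eta)\,|C\zeta|,\qquad a(\eta)^2=\sum_{x,x',y}J_{xy}^2G_{x'y}|\eta_x-\eta_{x'}|^2. \tag{10}$$

*For every matrix $P$ with entries in $[0,u]$,*

$$s|\langle R,P\rangle|\le\tfrac12\,nJ_*u. \tag{11}$$

*Proof.* Define symmetric $B\times B$ matrices $M^{xx'}=M^{x'x}$ by

$$M^{xx'}_{yy'}=-\tfrac12\big[\operatorname{Cov}(\nu_{xy},\nu_{x'y'})+\operatorname{Cov}(\nu_{xy'},\nu_{x'y})\big].$$

The columns of $\nu$ sum to one, so $\sum_{x'}M^{xx'}=0$. With (7), this gives the matrix inequalities

$$M^{xx'}\ge0\quad(x\ne x'),\qquad \sum_{x':\,x'\ne x}M^{xx'}=-M^{xx}\le\frac{\Gamma_x}m. \tag{12}$$

By (4) and (6),

$$R_{x'y'}=-\sum_{x,y}J_{xy}\big[\operatorname{Cov}(\nu_{x'y},\nu_{xy'})+\operatorname{Cov}(\nu_{xy},\nu_{x'y'})\big].$$

In other words, $R_{x'}=2\sum_xM^{xx'}J_x$. Using $\sum_{x'}M^{xx'}=0$ again,

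$$\eta^*R\zeta=2\sum_{x\ne x'}(\bar\eta_{x'}-\bar\eta_x)\,J_x^TM^{xx'}\zeta.$$

We apply the Cauchy–Schwarz inequality to the positive forms $M^{xx'}$ and to the sum. By (12),

$$J_x^TM^{xx'}J_x\le\frac1m\,J_x^T\Gamma_{x'}J_x\le\frac1m\sum_yG_{x'y}J_{xy}^2,\qquad \sum_{x\ne x'}\zeta^*M^{xx'}\zeta\le\frac1m|C\zeta|^2.$$

Since $2/m=1/s$, this proves (10).

Next, $\langle R,P\rangle=2\sum_{x,x'}P_{x'}^TM^{xx'}J_x$. Applying Cauchy–Schwarz and (12) separately to the terms $x=x'$ and $x\ne x'$ gives

$$|\langle R,P\rangle|\le\frac4m\Big(\sum_xJ_x^T\Gamma_xJ_x\Big)^{1/2}\Big(\sum_xP_x^T\Gamma_xP_x\Big)^{1/2}.$$

Each $P_x^T\Gamma_xP_x$ is the variance of a quantity in $[0,u]$, so it is at most $u^2/4$. Likewise $J_x^T\Gamma_xJ_x\le J_*^2/4$. This proves (11). ∎

The right side of (10) involves only differences of $\eta$ and of $\zeta$. This will compensate the infrared singularity of the magnon propagator.

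*The free magnons:* To avoid zero modes we use $\Delta_\varepsilon=\Delta+\varepsilon$ with $\varepsilon>0$.

**Lemma 6.** *There is a real $A\times B$ matrix $G_\varepsilon$ with $\|G_\varepsilon\|<1$ such that*

$$R(G_\varepsilon)=2\varepsilon G_\varepsilon,\qquad E_\varepsilon:=-s^2W-s\langle J,G_\varepsilon\rangle\to E_{\rm SW}\quad(\varepsilon\to0). \tag{13}$$

*Its rows and columns at uncoupled sites vanish. With $Q=1-G_\varepsilon G_\varepsilon^T$ and $v=(\eta,G_\varepsilon^T\eta)$ for any $\eta$,*

$$v^*\Delta v\le(D+\varepsilon)\,\eta^*Q\eta,\qquad \operatorname{Tr}Q^{-1}\le n\sqrt{\|\Delta_\varepsilon\|/\varepsilon}. \tag{14}$$

*Proof.* The matrix $\sigma\Delta_\varepsilon$ is symmetric for the scalar product defined by $\Delta_\varepsilon$. It therefore has a real eigenbasis $v_k$, with eigenvalues $\omega_k\neq0$, normalized by $v_k^T\sigma v_l=\delta_{kl}\operatorname{sgn}\omega_k$. By Sylvester's law, exactly $n$ eigenvalues are positive.

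The form $\sigma$ is positive definite on the span of the corresponding eigenvectors. This span is therefore a graph $\{(\eta,G_\varepsilon^T\eta)\}$ with $\|G_\varepsilon\|<1$. Its invariance under $\sigma\Delta_\varepsilon$ is the first equation of (13). An uncoupled site supports an eigenvector with eigenvalue $\pm\varepsilon$, which gives the vanishing rows and columns.

The positive eigenvalues sum to $\operatorname{Tr}(L_A+\varepsilon-JG_\varepsilon^T)$. Comparing with $\operatorname{Tr}\sigma\Delta_\varepsilon$ gives $\sum_k|\omega_k|=\operatorname{Tr}\Delta_\varepsilon-2\langle J,G_\varepsilon\rangle$. Since $\operatorname{Tr}\Delta=2W$, we get $E_\varepsilon\to E_{\rm SW}$.

For an eigenvector $v_k=(\eta_k,\zeta_k)$ with $\omega_k>0$, the eigenvalue equation gives

$$\eta_k^T(L_A+\varepsilon-\omega_k)\eta_k=\eta_k^TJ\zeta_k=\zeta_k^T(L_B+\varepsilon+\omega_k)\zeta_k\ge0.$$

Thus $\omega_k\le D+\varepsilon$. Expanding $v$ in these eigenvectors and using $v^*\sigma v=\eta^*Q\eta$ proves the first inequality of (14).

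Also $\eta_k^TQ\eta_l=\delta_{kl}$, so $\operatorname{Tr}Q^{-1}=\sum_{\omega_k>0}|\eta_k|^2$. We have

$$\varepsilon|v_k|^2\le v_k^T\Delta_\varepsilon v_k=\omega_k,\qquad \omega_k^2|v_k|^2=|\Delta_\varepsilon v_k|^2\le\|\Delta_\varepsilon\|\,\omega_k.$$

Together these give $|v_k|^4\le\|\Delta_\varepsilon\|/\varepsilon$, and the second inequality follows. ∎

*The error formula:* Put

$$X=GG_\varepsilon^T,\qquad Y=1-X,\qquad T=\tfrac12(Y+Y^T),\qquad \kappa=\sqrt{J_*(D+\varepsilon)}.$$

For a complex vector $\eta$ let $\zeta=G_\varepsilon^T\eta$, and define

$$p=\eta^*Q\eta,\qquad q=\sum_{x,y}G_{xy}|\eta_x-\zeta_y|^2=|C\zeta|^2+|\eta-G\zeta|^2.$$

Then

$$p+q=2\,\eta^*T\eta,\qquad |C\zeta|^2\le q,\qquad a(\eta)\le\kappa(\sqrt p+\sqrt q). \tag{15}$$

To obtain the last inequality, write $\eta_x-\eta_{x'}=(\eta_x-\zeta_y)+(\zeta_y-\eta_{x'})$ in (10) and use Minkowski's inequality. The first difference contributes $\sum J_{xy}^2|\eta_x-\zeta_y|^2\le J_*v^*\Delta v\le\kappa^2p$, by (14). The second contributes at most $\kappa^2q$, because $\sum_xJ_{xy}^2\le J_*D$.

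By (15), $T\ge Q/2>0$. Moreover $Y^{-1}=T^{-1/2}UT^{-1/2}$ with $\|U\|\le1$, since $U^{-1}$ is the identity plus a real antisymmetric matrix. It follows that

$$|\operatorname{Tr}XY^{-1}|\le\operatorname{Tr}T^{-1}\le2\operatorname{Tr}Q^{-1}.$$

Multiply $R$ on the right by $G_\varepsilon^T$, and eliminate $L_BG_\varepsilon^T$ using the transpose of the first equation of (13). This gives

$$RG_\varepsilon^T=YJG_\varepsilon^T-GJ^TY+[X,L_A]+2\varepsilon X.$$

Now multiply by $Y^{-1}$ and take the trace. The commutator drops out because $X$ commutes with $Y$. Using (5) and (14), we arrive at

$$\Big|E_0-E_\varepsilon-s\operatorname{Tr}\big(Y^{-1}RG_\varepsilon^T\big)\Big|=2\varepsilon s\,|\operatorname{Tr}XY^{-1}|\le4sn\sqrt{\varepsilon\|\Delta_\varepsilon\|}. \tag{16}$$

The three theorems are three estimates of the trace in (16).

*The general case (proof of Theorem 1):* Let $\mu$ be an eigenvalue of $Y^{-1}RG_\varepsilon^T$, with eigenvector $\eta$. Then $RG_\varepsilon^T\eta=\mu Y\eta$. By (10) and (15),

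$$s|\mu|\,|\eta^*Y\eta|\le\kappa(\sqrt p+\sqrt q)\sqrt q\le\frac{1+\sqrt2}2\,\kappa\,(p+q)=(1+\sqrt2)\,\kappa\operatorname{Re}\eta^*Y\eta.$$

Hence $s|\mu|\le(1+\sqrt2)\kappa$. The number of nonzero eigenvalues is at most the rank of $G_\varepsilon$. By Lemma 6, this is at most the size of the smaller sublattice before uncoupled spins were added. Letting $\varepsilon\to0$ in (16) proves (3). ∎

*The regular case (proof of Theorem 2):* Here $L_A$ and $L_B$ both equal $D$ times the identity. A singular value decomposition of $J$ shows that $G_\varepsilon$ is obtained by applying

$$\varphi(t)=\frac t{1+\sqrt{1-t^2}}$$

to the singular values of $J/(D+\varepsilon)$. The function $\varphi$ is an odd power series with nonnegative coefficients summing to one, and $\varphi(t)\le t$ on $[0,1]$. With $\|\cdot\|_2$ the Hilbert–Schmidt norm, it follows that

$$0\le(G_\varepsilon)_{xy}\le\frac1Z,\qquad \|G_\varepsilon\|_2^2\le\frac{\|J\|_2^2}{D^2}\le\frac nZ. \tag{17}$$

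Split the trace in (16) as $\langle R,G_\varepsilon\rangle+\operatorname{Tr}(RG_\varepsilon^TY^{-1}X)$. By (11) and (17), the first term contributes at most $nJ_*/(2Z)$ to the energy.

For the second term, (15) gives $a(\eta)\le2\kappa|T^{1/2}\eta|$. By (10), we can therefore write $sR=2\kappa\,T^{1/2}OC$ with $\|O\|\le1$. Then

$$s\operatorname{Tr}(RG_\varepsilon^TY^{-1}X)=2\kappa\operatorname{Tr}(OF_1F_2),$$

where

$$F_0=G_\varepsilon^TT^{-1/2},\qquad F_1=CF_0,\qquad F_2=T^{1/2}Y^{-1}XT^{1/2}=U-T=T^{1/2}GF_0U.$$

Let $g_k$ be the singular values of $G_\varepsilon$ in decreasing order. Since $T\ge Q/2$, the $k$th squared singular value of $F_0$ is at most $2g_k^2/(1-g_k^2)$. We also have $\|C\|\le1$ and $\|T\|\le2$. This gives $\|F_2\|\le3$, while (15) gives $\|F_1\|^2\le2$. The $k$th squared singular values of $F_1$ and $F_2$ are thus at most

$$\min\Big(2,\frac{2g_k^2}{1-g_k^2}\Big)\le4g_k^2\qquad\text{and}\qquad\min\Big(9,\frac{4g_k^2}{1-g_k^2}\Big)\le13g_k^2.$$

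So the second term contributes at most $2\kappa\|F_1\|_2\|F_2\|_2\le4\sqrt{13}\,\kappa n/Z$.

As $\varepsilon\to0$, we have $\kappa\to J_*\sqrt Z$. Since $Z\ge1$, $4\sqrt{13}+\frac12<15$ and $N=2n$, the theorem follows. ∎

*The hypercubic case (proof of Theorem 3):* Work on a torus of even side $L$, with $\varepsilon$ fixed. The trace in (16) equals $\langle R,P\rangle$, where

$$P=\sum_{l\ge0}(G_\varepsilon G^T)^lG_\varepsilon.$$

This matrix has nonnegative entries. In view of (11), we need only bound its largest entry.

The entries of $G$ and $G_\varepsilon$ depend only on $y-x$. The Fourier transform $g$ of $G$ satisfies $|g|\le1$. That of $G_\varepsilon$ is $g_\varepsilon=\varphi(t)$, with $t=D\gamma_k/(D+\varepsilon)$. The transform of $P$ is

$$\frac{g_\varepsilon}{1-g_\varepsilon\bar g}=\frac{g_\varepsilon}{1-g_\varepsilon^2}+\frac{g_\varepsilon^2}{1-g_\varepsilon^2}\cdot\frac{\bar g-g_\varepsilon}{1-g_\varepsilon\bar g}.$$

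The last fraction has modulus at most one, and $g_\varepsilon^2/(1-g_\varepsilon^2)=\frac12[(1-t^2)^{-1/2}-1]$. As $L\to\infty$, the second term therefore adds at most $n_d$ to any entry of $P$.

The first term equals $t/(2\sqrt{1-t^2})$. In real space it is a geometrically convergent positive combination of the simple random walk probabilities $p_l(r)$, with $l$ odd.

On $\mathbb Z^d$ these probabilities are largest at a unit vector $r$. Indeed, for $r$ with nonnegative coordinates, the reflection principle gives $p_l(r+2e_i)\le p_l(r)$ and $p_l(r+e_i+e_j)\le p_l(r)$. The mirror planes are $x_i=r_i+1$ and $x_i+x_j=r_i+r_j+1$. At a unit vector, $p_l=\int\gamma_k^{l+1}$. Therefore

$$\limsup_{L\to\infty}\max_{x,y}P_{xy}\le\int\frac{\gamma_k^2}{2\sqrt{1-\gamma_k^2}}+n_d=2n_d+\frac{c_d}2.$$

Insert this in (11) and (16), and divide by $N=2n$. Let $L\to\infty$ and then $\varepsilon\to0$. In this limit $E_\varepsilon/N\to-J_*d\,s(s+c_d)$, which proves the theorem. ∎

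*The bond energies:* Theorem 1 holds for all couplings, so it also controls correlations. Let $I$ be the matrix with rows $\sqrt{w_e}\,(e_x-e_y)^T$, so that $\Delta=I^TI$. The symmetric matrix $K=I\sigma I^T$ has the same nonzero eigenvalues as $\sigma\Delta$. The spin-wave energy of the bond $e$ is

$$h_e^{\rm SW}=w_e\frac{\partial E_{\rm SW}}{\partial w_e}=-s(s+1)w_e+\frac s2|K|_{ee},\qquad |K|=\sqrt{K^2}.$$

**Corollary 7.** *In every ground state of (1),*

$$\sum_e\big|\langle h_e\rangle-h_e^{\rm SW}\big|\le3\mathcal E+2\sqrt{3sW\mathcal E}.$$

*Proof.* Replace $w_e$ by $(1+t\theta_e)w_e$, with $\theta_e=\pm1$ and $0<t\le1$. Then $K$ becomes $\Theta K\Theta$, where

$$\Theta=\alpha+\beta\theta,\qquad \alpha^2+\beta^2=1,\qquad 2\alpha\beta=t,\qquad \alpha\ge\beta\ge0.$$

Its trace norm satisfies

$$\|\Theta K\Theta\|_1\ge\operatorname{Tr}(\operatorname{sgn}K\;\Theta K\Theta)\ge\sqrt{1-t^2}\,\|K\|_1+t\operatorname{Tr}\theta|K|.$$

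Since $\|K\|_1\le2W$, we get

$$E_{\rm SW}(t)\ge E_{\rm SW}+t\sum_e\theta_eh_e^{\rm SW}-sWt^2.$$

The variational principle gives $E_0(t)\le E_0+t\sum_e\theta_e\langle h_e\rangle$. Theorem 1 applies to the original model with error $\mathcal E$, and to the new one with error at most $2\mathcal E$.

Choose $\theta_e$ opposite in sign to $\langle h_e\rangle-h_e^{\rm SW}$. The sum in the corollary is then at most $3\mathcal E/t+sWt$. Minimizing over $t\le1$ finishes the proof. ∎

## 5 Discussion and summary

The mapping of [1] reproduces the spin model by means of an infinitely strong magnon interaction. Theorem 1 shows that this interaction and all anharmonic terms together shift the ground-state energy by only $O(1)$ per site. The classical energy is of order $s^2$ and the zero-point energy of order $s$.

The theorem covers ladders, trees, diluted lattices and random couplings. It also covers the chain, where the spin-wave correction to the magnetization diverges. There, with unit coupling, it gives

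$$\big|e_0+s(s+1-2/\pi)\big|<1.71\quad\text{for all }s.$$

On graphs with bounded couplings and coordination, Corollary 7 shows that the individual bond energies are also correct through order $s$, with mean error $O(\sqrt s)$.

On a $Z$-regular graph with equal couplings, $\varphi(t)\ge t/2$ shows that the zero-point correction has magnitude at least $sJ_*/4$ per site. By Theorem 2, free magnons give this correction with relative error $O(1/(s\sqrt Z))$. This includes $s=\frac12$ and needs no assumption on the connectivity of the graph.

The standard values [4] are $(c_2,n_2)\approx(0.158,0.197)$ and $(c_3,n_3)\approx(0.097,0.078)$. With them, the error in Theorem 3 is below $0.119J_*$ for $d=2$ and $0.052J_*$ for $d=3$. The resulting lower bound improves Anderson's bound [6], $e_0\ge-J_*(ds^2+s/2)$, for all $s\ge1$ on the square lattice and for all $s$ on the cubic lattice. Table 1 gives examples.

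**Table 1.** Energy per site in units of $J_*$. The last column is rounded down.

| $d$ | $s$ | Spin-wave value | Lower bound of [6] | Lower bound of Theorem 3 |
|---|---|---|---|---|
| 2 | 1/2 | −0.66 | −0.75 | −0.78 |
| 2 | 1 | −2.32 | −2.50 | −2.44 |
| 2 | 5/2 | −13.29 | −13.75 | −13.41 |
| 3 | 1/2 | −0.90 | −1.00 | −0.95 |
| 3 | 1 | −3.29 | −3.50 | −3.35 |
| 3 | 5/2 | −19.48 | −20.00 | −19.54 |

For the spin-$\frac12$ square lattice, the computer-assisted bounds of [9] are much sharper than ours. The gain here is uniformity in the spin and in the graph. We do not treat the sublattice magnetization, positive temperature or frustrated couplings, and we do not claim that the dependence on $Z$ is optimal.

In summary, negative correlation of the valence bonds turns the first-order decoupling into a controlled approximation. It shows that free magnons give the ground-state energy of every unfrustrated Heisenberg model up to an explicit error independent of $s$, and this order in $s$ cannot be improved.

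## References

1. B.-G. Liu and G. Czycholl, arXiv:cond-mat/9711086.
2. T. Holstein and H. Primakoff, Phys. Rev. **58**, 1098 (1940).
3. M. Vogl, P. Laurell, H. Zhang, S. Okamoto and G. A. Fiete, arXiv:2006.06871; J. König and A. Hucht, arXiv:2008.11139.
4. P. W. Anderson, Phys. Rev. **86**, 694 (1952); R. Kubo, Phys. Rev. **87**, 568 (1952).
5. T. Oguchi, Phys. Rev. **117**, 117 (1960).
6. P. W. Anderson, Phys. Rev. **83**, 1260 (1951).
7. E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973); see also V. B. Bulchandani and S. Piddock, arXiv:2401.12968.
8. F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).
9. J. Wang et al., Phys. Rev. X **14**, 031006 (2024); N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.
10. S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401; C. Rayudu and J. Takahashi, arXiv:2607.10765; D. Wei, arXiv:2609.26802; S. Wayland, Z. Jorquera and A. Kolla, arXiv:2610.03670.
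11. M. Correggi, A. Giuliani and R. Seiringer, Commun. Math. Phys. **339**, 279 (2015); A. Klippel, arXiv:2608.25506; OpenAI, *Bloch's law for finite-range Heisenberg ferromagnets in three dimensions*, preprint (2026), github.com/openai/math.
12. W. Marshall, Proc. R. Soc. A **232**, 48 (1955); E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).
13. S. Liang, B. Douçot and P. W. Anderson, Phys. Rev. Lett. **61**, 365 (1988); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); A. W. Sandvik, Phys. Rev. Lett. **95**, 207203 (2005).
14. K. S. D. Beach, arXiv:0707.0297; Phys. Rev. B **79**, 224431 (2009).
15. R. F. Bishop, J. B. Parkinson and Y. Xian, Phys. Rev. B **44**, 9425 (1991).
16. T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605.
17. J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009).
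18. J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009).
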